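\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{reduction}[theorem]{Reduction}
\newtheorem*{thmun}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
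\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cnt}{\operatorname{N}}

\title{Periodic subvarieties of polarized dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic subvarieties of a polarized endomorphism $f$ of a complex projective variety $X$ of any dimension, with no bound on their degrees or periods. Our main result is that those of dimension strictly between $0$ and $\dim X$ are Zariski dense if and only if an iterate of $f$, lifted to a finite cover of $X$, preserves a nontrivial rational fibration. When there is no such fibration and $f$ does not come from an algebraic group, we also determine all periodic subvarieties of $X^N$ which project onto the factors. They are generated by one endomorphism and one finite group. This extends to every dimension the description obtained by Medvedev and Scanlon for polynomials in one variable.

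It follows that, in the absence of a fibration, every infinite orbit is Zariski dense or enters one fixed proper closed set. We also obtain a form of the Julia--Fatou--Ritt theorem on commuting maps in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety of dimension $n$ and let $f:X\to X$ be a \emph{polarized} endomorphism, so that $f^*L\cong L^{\otimes q}$ for an ample line bundle $L$ and an integer $q\geq2$. Every endomorphism of $\PP^n$ of degree greater than one is an example. We wish to know which irreducible subvarieties $Z\subseteq X$ are \emph{periodic}, in the sense that $f^m(Z)=Z$ for some $m\geq1$. Periodic points are always Zariski dense~\cite{Fa03}. The question concerns \emph{intermediate} subvarieties, those with $0<\dim Z<n$. The dynamical Manin--Mumford, Mordell--Lang and dense orbit conjectures are all stated in terms of them~\cite{Zh,BGT}.

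For a coordinatewise action of polynomials the question was answered by Medvedev and Scanlon~\cite{MS}. They used the trichotomy for difference fields~\cite{CH1} to reduce it to plane curves, and a refinement of Ritt's theory of decompositions to find the curves. Pakovich~\cite{Pa} then treated rational functions. Two difficulties appear when the building blocks of a system have dimension greater than one. First, there is no Ritt theory. Second, a building block may have intermediate periodic subvarieties of its own. The trichotomy says nothing about these, since it sees subvarieties which move in algebraic families and does not see a sequence of isolated subvarieties of unbounded degree.

We overcome both difficulties. By a \emph{cover} of $(X,f)$ we mean a finite cover of $X$ together with a lift of an iterate of $f$. If a cover preserves a fibration, then its periodic fibres give a dense set of periodic subvarieties. Our main theorem is the converse.

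\begin{thmun}[Theorem~\ref{main}]
For a polarized endomorphism $f:X\to X$ the following are equivalent.
\begin{enumerate}
\item The intermediate periodic subvarieties are Zariski dense in $X$.
\item An iterate of $f$ preserves an algebraic family of intermediate subvarieties whose union is dense in $X$.
\item Some cover of $(X,f)$ has an equivariant dominant rational map to a variety of dimension strictly between $0$ and $n$.
\end{enumerate}
\end{thmun}

We call $(X,f)$ \emph{simple} when (2) fails. A simple system therefore has only finitely many maximal intermediate periodic subvarieties. For instance, an endomorphism of $\PP^2$ has finitely many periodic curves unless an iterate preserves a one-parameter family of curves.

Our second theorem describes the algebraic relations among several copies of a simple system. We must set aside the systems \emph{of group type} (Definition~\ref{defsimple}). On $\PP^1$ these are the power, Chebyshev and Latt\`es maps.

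\begin{thmun}[Theorem~\ref{powers}]
Let $(X,f)$ be simple and not of group type. There are a normal projective variety $Y$, a generically finite surjection $p:Y\to X$, a finite group $G\subseteq\Aut(Y)$ and a finite endomorphism $h$ of $Y$ with $Gh=hG$, such that $f$ lifts to an element of $Gh^r$ for some $r\geq1$, and such that the following holds for every $N$. The periodic subvarieties of $X^N$ which project onto each factor are exactly the products, over the blocks $I$ of a partition of $\{1,\ldots,N\}$, of varieties
$$
\{(p\circ\gamma_i\circ h^{a_i}(y))_{i\in I}~:~y\in Y\},\qquad \gamma_i\in G,\quad a_i\geq0.
$$
\end{thmun}

Every system on a curve is simple, so for $n=1$ this is a form of the descriptions in~\cite{MS,Pa}. Those papers are more explicit, and \cite{MS} also treats skew-invariant varieties, which we do not. Our finiteness statements are not effective, and we do not list all the periodic subvarieties of a system which fails to be simple.

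The earlier results in the direction of the first theorem that we know of restrict either the map or the subvarieties. Fakhruddin~\cite{Fa14} proved that a generic endomorphism of $\PP^n$ has no intermediate periodic subvariety, so it is simple. Xie~\cite{Xie} studied periodic curves of regular polynomial endomorphisms of the plane under conditions at infinity. Zhong~\cite{Zho} treated periodic curves of bounded degree for regular polynomial endomorphisms. Cantat~\cite{Ca} showed that infinitely many \emph{totally} invariant hypersurfaces force an invariant rational function.

Here are two applications. The first sharpens, for simple systems, the question about dense orbits raised in~\cite{Zh,MS}.

\begin{thmun}[Theorem~\ref{orbits}]
If $(X,f)$ is simple, there is a proper closed subset $X_0\subset X$ such that every orbit of $f$ is finite, Zariski dense, or eventually contained in $X_0$.
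\end{thmun}

The second concerns commuting maps. Julia, Fatou and Ritt classified them on $\PP^1$ (see~\cite{Ri}). Dinh and Sibony~\cite{DS} treated endomorphisms of $\PP^n$ with multiplicatively independent degrees, and Kaufmann~\cite{Ka} studied the remaining case on $\PP^2$. We need no condition on degrees or dimension.

\begin{thmun}[Theorem~\ref{commute}]
Let $(X,f)$ be simple and not of group type. A dominant rational self-map of $X$ which commutes with an iterate of $f$ has finite order or has an iterate in common with $f$.
\end{thmun}

Both main theorems come from the study of one field, the function field $K_\infty$ of the tower $\cdots\to X\to X\to X$ defined by $f$. Our replacement for Ritt's theory is Lemma~\ref{gap}. It says that on a simple system every divisor which is not totally invariant has degree at least a fixed multiple of the anticanonical degree, uniformly over the varieties in the tower. This lets us use the Riemann--Hurwitz formula much as on $\PP^1$. We deduce that $K_\infty$ has few invariant subfields and no automorphisms over $\CC(X)$.

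For the first theorem we average over a dense set of periodic cycles. Recurrence lets us observe one subvariety at $k$ widely separated times. If it were often tangent to a fixed divisor, an auxiliary polynomial would vanish on it about $\sqrt{k}$ times too much. A second argument of this kind shows that its lifts to a finite cover meet conjugate divisors equally often. On the other hand, $f$ is nearly unramified along almost every one of these subvarieties. Together these facts produce an automorphism of $K_\infty$, which is a contradiction.

Several ingredients are adapted from elsewhere. Finite stable extensions are familiar from difference algebra~\cite{CH1}, and the proof of Proposition~\ref{families} is a version of the jet argument of Pillay and Ziegler~\cite{PZ}. Lemma~\ref{symm} uses units as in~\cite{Ca}. Recurrence in Noetherian spaces goes back to Favre and Gignac (see~\cite{Gi}). Detecting multiple zeros through the common zeros of a function and its derivative follows Corvaja and Zannier~\cite{CZ}.

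In Section~\ref{coarse} we fix notation, dispose of the systems of group type, and translate covers into the language of difference fields. Section~\ref{levels} is devoted to the subfields of $K_\infty$, and Section~\ref{classif} derives the second theorem from it. In Section~\ref{average} we set up the averaging. In Section~\ref{tangency} we prove the estimates on tangency and ramification, and with them the first theorem. Section~\ref{applications} contains the applications.

\section{Coarse structure of polarized systems}
\label{coarse}

In this section we prove the easy implications of the main theorem. We then reduce both theorems to systems all of whose covers are dominated by the iterates of $f$.

\subsection{Covers and invariant families}

\begin{nota}
Varieties are irreducible and defined over $\CC$. Throughout, $(X,f)$, $L$, $q$ and $n\geq1$ are as in the introduction, so $f$ is finite of degree $q^n$. Replacing $L$ by a power, we assume that it embeds $X$ as a projectively normal variety.

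Put $K=\CC(X)$ and $\sigma=f^*:K\to K$. We fix an algebraic closure $\Omega$ of $K$ and an extension of $\sigma$ to an automorphism of $\Omega$. Put $K_j=\sigma^{-j}K$ for $j\in\ZZ$, and $K_\infty=\bigcup_jK_j$. Juxtaposition of fields denotes their compositum.

For a finite extension $F/K$, let $X_F$ be the normalization of $X$ in $F$. Thus $X_{K_j}\to X$ is the map $f^j:X\to X$ for $j\geq0$. The extension $FK_j/K_j$, which $\sigma^j$ identifies with $K\sigma^jF/K$, is a component of the pullback of $X_F$ by $f^j$.
\end{nota}

\begin{Def}
\label{defsimple}
A \emph{cover} of $(X,f)$ is a pair $(Y,g)$, where $Y=X_F$ for a finite extension $F/K$ and $g$ is an endomorphism of $Y$ lifting an iterate of $f$. To give $g$ is to give an endomorphism of $F$ extending a positive power of $\sigma$.

An \emph{invariant family} is an irreducible locally closed subset $V$ of the Chow variety of $X$, parametrizing intermediate subvarieties $W_v$ with dense union, such that for some $m\geq1$ the variety $f^m(W_v)$ belongs to $V$ for general $v$. The system is \emph{simple} if it has no invariant family.

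The system is \emph{of group type} if some cover $(Y,g)$ has a nonconstant rational map $\phi$ to a torus or an abelian variety with $\phi\circ g=\psi\circ\phi$, where $\psi$ is a group endomorphism followed by a translation. For brevity, a simple system which is not of group type is called \emph{rigid}.
\end{Def}

Covers are polarized by the pullback of $L$. Covers and iterates of simple systems are simple, because an invariant family may be pushed forward. Hence covers and iterates of rigid systems are rigid. If $Z$ is periodic, some component of its preimage in a cover is periodic, since an iterate of $g$ acts on the finite set of these components.

\begin{prop}
\label{families}
The system $(X,f)$ fails to be simple if and only if some cover $(Y,g)$ has a subfield $\CC\subset E\subset\CC(Y)$ with $g^*E\subseteq E$ and $0<\operatorname{trdeg}E<n$. In that case the intermediate periodic subvarieties are dense.
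\end{prop}

\begin{proof}
Given $E$, we may assume that it is algebraically closed in $\CC(Y)$. The general fibres of the corresponding rational map then give an invariant family.

Conversely, let $V$ be an invariant family of $e$-dimensional varieties. We may take $m=1$. For general $v$ write $f(W_v)=W_{\phi(v)}$. The two varieties have the same degree, so $f_*W_v=q^eW_{\phi(v)}$. Push-forward of cycles therefore extends $\phi$ to an endomorphism of the normalization $\overline V$ of the closure of $V$. The ample Chow class $\Lambda$ has, on a curve in $\overline V$, the degree of the $(e+1)$-cycle swept out by that curve. Hence $\phi^*\Lambda\equiv q\Lambda$. By~\cite[Theorem 5.1]{Fa03} the periodic points of $\phi$ are dense, which proves the last assertion.

Let $\cW\subseteq\overline V\times X$ be the total space. The self-map $(\phi,f)$ of $\cW$ has degree $q^{\dim\cW}$. If $(v,x)$ maps to a general point $(v',x')$, then $f$ is \'etale at $x$ and $W_{v'}$ is smooth at $x'$. So $W_v$ is the only component of $f^{-1}(W_{v'})$ through $x$. The degree is thus at most $q^n$, and $\dim\cW=n$. We take $Y=X_{\CC(\cW)}$ and $E=\CC(V)$.
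\end{proof}

\begin{lemma}
\label{indep}
If $(X,f)$ is simple, $u\in K\smallsetminus\CC$ and $m\geq1$, then $u,\sigma^mu,\ldots,\sigma^{(n-1)m}u$ are algebraically independent.
\end{lemma}

\begin{proof}
Once one of the $\sigma^{im}u$ is algebraic over the earlier ones, so are all later ones. Apply Proposition~\ref{families} to the field which they generate.
\end{proof}

\begin{prop}
\label{grouptype}
If $(X,f)$ is simple and of group type, then its intermediate periodic subvarieties are not dense.
\end{prop}

\begin{proof}
Let $\phi:Y\dashrightarrow A$ be as in Definition~\ref{defsimple}, and let $Y'$ be the closure of its image. By simplicity $\phi$ is generically finite. If the proposition fails, there is an intermediate periodic $Z\subset Y$ on which $\phi$ is generically defined and generically finite. Let $Z'$ be the closure of its image.

An iterate of $\psi$ induces self-maps of $Y'$ and $Z'$ of degree greater than one, so neither is of logarithmic general type. By the theorem of Ueno and Iitaka~\cite{Ue,Ii}, their connected stabilizers $S_{Y'}$ and $S_{Z'}$ are nontrivial. The maps from $Y$ to $A/S_{Y'}$ and $A/S_{Z'}$ are equivariant for an iterate. The first is not generically finite, so it is constant, and $Y'$ is a coset. The image of the second then has dimension $n-\dim S_{Z'}$, which contradicts simplicity.
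\end{proof}

We use two results from birational geometry.

\begin{fact}[\cite{NZ}, {\cite[Theorem 1.21]{GKP}}]
\label{factNZ}
A polarized system on a normal variety which is not uniruled has a cover which is an abelian variety.
\end{fact}

\begin{fact}[\cite{PS}, \cite{Bi}]
\label{jordan}
There is a constant $J=J(n)$ such that every finite group of birational transformations of a rationally connected $n$-fold has an abelian subgroup of index at most $J$.
\end{fact}

The maximal rationally connected fibration is equivariant~\cite[IV.5.5]{Ko}. By Proposition~\ref{families} and Fact~\ref{factNZ}, a rigid system is therefore rationally connected. In particular its group $\Cl(X)$ of Weil divisor classes is finitely generated. We write $\rho$ for its rank.

\subsection{Divisors and their masses}

On a normal projective variety of dimension $d\geq1$ with an ample class $L$, the \emph{mass} of a Weil divisor $D$ is
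$$
\mu(D)=(D\cdot L^{d-1})/(L^d).
$$
A finite cover $\pi$ carries the class $\pi^*L$ unless we say otherwise, and then $\mu(\pi^*D)=\mu(D)$. If $R$ is its ramification divisor and $B$ its reduced branch divisor, then
\begin{equation}
\label{RB}
\mu(R)\leq\mu(B)\leq\deg(\pi)\,\mu(R),\qquad\text{and }\ \mu(B)\leq2\mu(R)\ \text{ if $\pi$ is Galois.}
\end{equation}
These inequalities hold separately over each prime divisor. The mass of $B$ does not increase under a finite base change. On $X$, with the class $L$ on both sides, we have $\mu(f^*D)=q\mu(D)$. We write $\omega_X$ for the canonical class.

\begin{Def}
A prime divisor of $X$ is \emph{free} if it is not a branch divisor of any iterate of $f$. It is \emph{exceptional} if only finitely many prime divisors are mapped to it by iterates of $f$, and \emph{ordinary} otherwise.
\end{Def}

If $B$ is free, then $f^{t*}B$ is reduced and its components are free. If $D$ is ordinary, then for every $t$ some component of $f^{-t}D$ does not lie in $\bigcup_{i<t}f^{-i}D$.

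\begin{lemma}
\label{exc}
A prime divisor $D$ is exceptional if and only if $\ord_D\circ\,\sigma^m=q^m\ord_D$ for some $m\geq1$. Free divisors are ordinary. A prime divisor of a cover is exceptional if and only if its image in $X$ is.
\end{lemma}

\begin{proof}
Suppose that the backward orbit $S$ of $D$ is finite. Since $f^{-1}S\subseteq S$ maps onto $S$, the map $f$ permutes $S$, and $f^{-m}D=D$ for some $m$. Comparing masses gives $f^{m*}D=q^mD$. Conversely, the identity of valuations implies that $f^m(D)=D$ with ramification index $q^m$. As $f^m|_D$ has degree $q^{m(n-1)}$, there is no other preimage. Thus exceptional divisors are not free. For covers, use the definition in one direction and the identity in the other.
\end{proof}

\begin{lemma}
\label{units}
Let $(X,f)$ be rigid.
\begin{enumerate}
\item A rational function with no zero or pole along any ordinary divisor is constant. There are at most $\rho$ exceptional divisors.
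\item Given more than $\rho+n$ prime divisors, there are nonzero functions $w_1,\ldots,w_r$ with all zeros and poles among them, such that $w_1+\cdots+w_r=0$, no proper subset of the $w_i$ is linearly dependent over $\CC$, and $w_1/w_2$ is nonconstant.
\end{enumerate}
\end{lemma}

\begin{proof}
A function $u$ as in (1) satisfies $\sigma^mu=cu^{q^m}$ for some $m$ and $c$. It is constant because the system is not of group type. So the exceptional divisors are independent in $\Cl(X)$. In (2) we find $n+1$ functions supported on the given divisors which are multiplicatively independent modulo constants. They are algebraically dependent. Take a minimal linearly dependent set of monomials in them and rescale.
\end{proof}

\subsection{From covers to difference fields}

\begin{lemma}
\label{tower}
Let $(X,f)$ be rigid and let $M\subseteq\Omega$ be a Galois extension of $K$ with $\sigma M\subseteq M$. If $M/K$ is branched along only finitely many prime divisors, then it is finite.
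\end{lemma}

\begin{proof}
By purity, $\Pi=\Gal(M/K)$ is a quotient of the profinite fundamental group of a smooth open set. So it is topologically finitely generated. The intersection $\Pi_s$ of its open subgroups of index at most $s$ is open and normal, and it is preserved by the endomorphism $\gamma\mapsto\sigma^{-1}\gamma\sigma$. The fixed field of $\Pi_s$ is therefore stable under $\sigma$. It defines a cover, which is rationally connected. By Fact~\ref{jordan}, $\Pi_J$ has abelian image in every $\Pi/\Pi_s$. Passing to a cover, we may assume that $\Pi$ is abelian.

By Kummer theory $\Pi$ is dual to a $\sigma$-stable subgroup $\Lambda$ of $K^*\otimes\QQ/\ZZ$. Let $U$ be a smooth open set over which $M$ is unbranched, and let $E=\cO(U)^*/\CC^*$, a lattice of finite rank. The group $\Lambda$ maps to zero in $\Div(U)\otimes\QQ/\ZZ$. Since $\Cl(U)$ has finite torsion, $\Lambda_0=\Lambda\cap(E\otimes\QQ/\ZZ)$ has finite index in $\Lambda$.

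The elements $u\in E$ with $\sigma^iu\in E$ for all $i\geq0$ form a $\sigma$-stable lattice. This lattice defines an equivariant map to a torus, so it is zero. Hence for some $j$ the map
$$
E\to\Div(U)^j,\qquad u\mapsto(\dv_U\sigma^iu)_{1\leq i\leq j},
$$
is injective. Its tensor product with $\QQ/\ZZ$ has finite kernel, and that kernel contains $\Lambda_0$.
\end{proof}

Until the end of Section~\ref{classif}, \emph{unramified} means unbranched along every ordinary divisor.

\begin{corollary}
\label{maxur}
If $(X,f)$ is rigid, the maximal unramified extension of $K$ is finite and stable under $\sigma$. The map $f$ ramifies along some ordinary divisor.
\end{corollary}

\begin{proof}
Pullback by $f$ preserves unramified extensions, so Lemma~\ref{tower} applies. If $f$ were unramified, the infinite extension $K_\infty/K$ would be unramified.
\end{proof}

\begin{Def}
A finite Galois extension $F/K$ is \emph{stable} if $K\sigma^mF=F$ for some $m\geq1$. The system is \emph{saturated} if $K$ has no nontrivial stable extension.
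\end{Def}

We shall use the following observation twice. Let $\tau\in\Aut(\Omega)$ extend $\sigma^m|_K$, and let $F/K$ be finite with $K\tau F=F$. Then the Galois closure $F'$ of $F$ is stable. Indeed, $K\sigma^mF'=K\tau F'$ is Galois over $K$, contains $F$, and has degree at most $[F':K]$.

\begin{prop}
\label{saturate}
Every rigid system has a saturated cover to which $f$ itself lifts.
\end{prop}

\begin{proof}
Let $F=K\sigma^mF$ be stable. The finite set of its branch divisors is mapped into itself by $f^m$, so its members are preperiodic. If one of them, $B$, were free, every component of $f^{mj*}B$ would be a branch divisor. This is impossible, since these reduced divisors have unbounded mass. So $F$ is branched only along the set $P$ of preperiodic divisors which are not free. This set is finite, being contained in the forward orbits of the preperiodic ramification divisors of $f$.

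By Lemma~\ref{tower} the compositum $K'$ of all stable extensions is finite over $K$, and $K\sigma K'=K'$. If $F$ is stable over $K'$, then $K\sigma^mF=K'\sigma^mF=F$ for some $m$. By the observation, $F\subseteq K'$.
\end{proof}

\begin{lemma}
\label{embed}
Let $(X,f)$ be saturated. If $F/K$ is finite and $\tau:F\to F$ extends $\sigma^m$, where $m\geq1$, then $\tau^jF\subseteq K$ for some $j$.
\end{lemma}

\begin{proof}
The decreasing sequence $K\tau^jF$ reaches a field $F'$ with $K\tau F'=F'$. By the observation, $F'=K$.
\end{proof}

\begin{lemma}
\label{freebranch}
Let $(X,f)$ be saturated, and let $W\subset\Omega$ be finite over $K$ with $W\not\subseteq K_\infty$. There are $j_0$ and a free divisor $B$ such that for all $j\geq j_0$ the extension $K\sigma^jW/K$ is branched along every component of $f^{-(j-j_0)}B$, and its Galois closure is linearly disjoint from $K_\infty$ over $K$.
\end{lemma}

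\begin{proof}
Let $F_j$ be the Galois closure. It has the same branch divisors, and $F_j\neq K$. As $F_{j+1}\subseteq K\sigma F_j$, the degrees $[F_j:K]$ are constant from some $j_1$ on. From there on $F_{j+1}=K\sigma F_j$, and $F_j$ is linearly disjoint from $K_\infty$. It now suffices to find $j\geq j_1$ for which $F_j$ has a free branch divisor.

Suppose there is none. A branch divisor of $F_j$ then has the form $f^i(C)$, where $C$ is a ramification divisor of $f$ and $f^{i+j-j_1}(C)$ is a branch divisor of $F_{j_1}$. For large $j$ this forces $C$ to be preperiodic. So the $F_j$ are eventually branched within one finite set. There are finitely many such extensions of bounded degree, so $F_j=F_{j+m}$ for some $j\geq j_1$ and $m\geq1$. Then $F_j$ is stable, a contradiction.
\end{proof}

\section*{Outline of Sections~\ref{levels}--\ref{tangency}}

Lemma~\ref{freebranch} recognizes $K_\infty$ by ramification: a finite extension whose branching becomes negligible along the tower lies in $K_\infty$. We apply it twice to a conjugate of one of the fields $K_j$. In Section~\ref{levels} the conjugation is over an invariant subfield of $K_\infty$. In Section~\ref{tangency} it is over a limit of function fields of periodic subvarieties. In the second case we only know that the branching is negligible \emph{on those subvarieties}, and Proposition~\ref{lifts} shows that this is enough. Sections~\ref{average} and~\ref{tangency} do not depend on Section~\ref{classif}.

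\section{Subfields of the tower}
\label{levels}

In this section $(X,f)$ is rigid and saturated. We show that $K_\infty$ has few invariant subfields.

\subsection{A Riemann--Hurwitz calculus}

\begin{Def}
A \emph{level} is a field $F$ with $\sigma F\subseteq F$ and $K_i\subseteq F\subseteq K_j$ for some $i,j\in\ZZ$.
\end{Def}

For any $i\in\ZZ$ the field $K_i$ has the model $X$ with the class $q^iL$. By normalization every level $F$ has a model $X_F$ with an ample rational class. Inclusions of levels give finite maps compatible with these classes. Each $X_F$ is a rigid system, whose endomorphism we again call $f$. It is finitely covered by $X$, so $\Cl(X_F)$ has rank at most $\rho$.

Let $\mathcal E_F$ be the sum of its exceptional divisors, and put
$$
\chi(F)=-\mu(\omega_{X_F}+\mathcal E_F).
$$
Then $\chi(\sigma F)=q\chi(F)$. For levels $F\subseteq F'$, Lemma~\ref{exc} and the ramification formula give
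\begin{equation}
\label{RH}
\chi(F)-\chi(F')=\mu(R_{F'/F}),
\end{equation}
where $R_{F'/F}$ is the ordinary part of the ramification divisor. In particular $(q-1)\chi(F)=\mu(R_{F/\sigma F})$, which is positive by Corollary~\ref{maxur}.

\begin{lemma}
\label{gap}
Put $c=q^{-(\rho+n)}$. For every level $F$ and every ordinary divisor $D$ of $X_F$ we have $\mu(D)\geq c\chi(F)$. Hence $\chi(F)\geq(1+c)\chi(F')$ whenever an extension $F'/F$ of levels is ramified.
\end{lemma}

\begin{proof}
The set $\bigcup_{i\leq\rho}f^{-i}D$ has more than $\rho$ components, so it supports the divisor of a nonconstant function $u$. By Lemma~\ref{indep} the form
$$
\frac{du}{u}\wedge\frac{d\sigma u}{\sigma u}\wedge\cdots\wedge\frac{d\sigma^{n-1}u}{\sigma^{n-1}u}
$$
is nonzero. Its poles are simple and lie in $\bigcup_{i<\rho+n}f^{-i}D$. Hence
$$
\chi(F)\leq-\mu(\omega_{X_F})\leq\sum_{i<\rho+n}q^i\mu(D)\leq c^{-1}\mu(D).
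$$
For the last assertion, apply this on $X_{F'}$ to a component of $R_{F'/F}$ and use~\eqref{RH}.
\end{proof}

\begin{lemma}
\label{galois}
There is $c'>0$ such that $\chi(F')\geq c'\chi(F)$ for every Galois extension $F'/F$ of levels.
\end{lemma}

\begin{proof}
Let $\pi:X_{F'}\to X_F$ be the projection. By~\eqref{RB}, \eqref{RH} and Lemma~\ref{gap}, it has at most $2/c$ ordinary branch divisors. The Galois group preserves $\sigma F'$, since this field is Galois over $\sigma F\subseteq F$. So it preserves the nonzero divisor $R=R_{F'/\sigma F'}$. Hence there is an ordinary $D\subset X_F$ whose whole preimage lies in the support of $R$.

For some $j\leq2/c$ there is a component $D_1$ of $f^{-j}D$ which is not a branch divisor of $\pi$. Then $\pi^*D_1$ is reduced, so $\pi^*D_1\leq f^{j*}R$. We obtain
$$
c\chi(F)\leq\mu(D_1)\leq q^{2/c}(q-1)\chi(F').\qedhere
$$
\end{proof}

The next lemma holds for every rigid system, saturated or not.

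\begin{lemma}
\label{symm}
Let $\Gamma\subseteq\Aut(K/\CC)$ be a group which preserves $\sigma^jK$ for all $j\geq0$ and permutes the valuations of the ordinary divisors. Then $\Gamma$ is finite. Any automorphism of $K/\CC$ commuting with a positive power of $\sigma$ permutes these valuations.
\end{lemma}

\begin{proof}
The finite set $S_j$ of ordinary ramification divisors of $f^j$ is permuted by $\Gamma$. We have $S_j\cup f^{-1}S_j\subseteq S_{j+1}$, and $|S_j|\to\infty$ by Corollary~\ref{maxur}. Choose a relation $w_1+\cdots+w_r=0$ as in Lemma~\ref{units}, supported on some $S_j$. Let $\Gamma_0$ be the subgroup of finite index which fixes every member of $S_{j+n}$.

For $\gamma\in\Gamma_0$ and $0\leq i<n$, the ratio $\gamma(\sigma^iw_a)/\sigma^iw_a$ is constant by Lemma~\ref{units}(1). By minimality of the relation it does not depend on $a$. So $\Gamma_0$ fixes the functions $\sigma^i(w_1/w_2)$. They form a transcendence basis by Lemma~\ref{indep}, and $\Gamma_0$ is finite.

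For the last assertion, consider the normalized graph of the corresponding birational map. It is a polarized system. The divisors contracted by either projection form a finite backward invariant set, so they are exceptional. By the criterion of Lemma~\ref{exc}, each projection matches the ordinary divisors of the graph with those of $X$.
\end{proof}

\subsection{Finiteness of levels}

\begin{prop}
\label{chain}
Let $K=E_0\subsetneq E_1\subsetneq\cdots$ be levels with $K\sigma E_{k+1}=E_k$ for all $k$. Then $\bigcup_kE_k=K_\infty$.
\end{prop}

\begin{proof}
Let $M$ be the union and suppose $M\neq K_\infty$. Then $M=K\sigma M$ and $M\neq\sigma M$. By Corollary~\ref{maxur}, infinitely many of the extensions $E_{k+1}/E_k$ are ramified. So $\chi(E_k)\to0$ by Lemma~\ref{gap}.

\emph{The extension $K_\infty/M$ is Galois.} Let $\gamma\in\Gal(\Omega/M)$ and $W=\gamma K_s$, where $s\geq0$. The extension $WE_k/E_k$ is isomorphic to the extension of levels $K_sE_k/E_k$. By~\eqref{RB} and~\eqref{RH}, its ordinary branch divisors have total mass at most $q^{ns}\chi(E_k)$. The same bound holds for $WK_j/K_j$ once $K_j\supseteq E_k$. So the mass of the ordinary branch divisors of $WK_j/K_j$ tends to zero.

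If $W\not\subseteq K_\infty$, Lemma~\ref{freebranch} shows that this mass, taken with respect to $q^jL$, is at least $q^{-j_0}\mu(B)$. Hence $W\subseteq K_\infty$, as required.

\emph{It is abelian.} Every finite quotient of $\Pi=\Gal(K_\infty/M)$ acts faithfully on a finite extension of $K$ inside $K_\infty$, and hence on a rationally connected variety. By Fact~\ref{jordan} and compactness, $\Pi$ has an open abelian subgroup. The closed subgroups $\Gal(K_\infty/\sigma^{-j}M)$ decrease to the identity, so one of them is abelian. Each is isomorphic to $\Pi$.

\emph{The extensions $E_i/\sigma E_{i+1}$ are eventually unramified.} Choose $s$ with $(1+c)^s>1/c'$. Since $K_\infty/\sigma^sM$ is abelian, the finite extension $M=K\sigma^sM$ of $\sigma^sM$ is Galois. So for large $k$ the field $E_k=K\sigma^sE_{k+s}$ is Galois over $\sigma^sE_{k+s}$. By Lemmas~\ref{gap} and~\ref{galois}, some step of
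$$
E_k\supseteq\sigma E_{k+1}\supseteq\cdots\supseteq\sigma^sE_{k+s}
$$
is unramified. Thus $E_i/\sigma E_{i+1}$ is unramified for some $i$. For $i'\geq i$ we have $E_{i'}=E_i\,\sigma E_{i'+1}$, so the same is true of $i'$.

\emph{Conclusion.} Let $F$ be the maximal unramified extension of $E_i$. By Corollary~\ref{maxur} it is the function field of a rigid system. For every $s\geq0$ it is also the maximal unramified extension of $\sigma^sE_{i+s}$, so it is Galois over this field, with group $\Gamma_s$, say. Each of the steps above has degree at least $[M:\sigma M]\geq2$, so the $\Gamma_s$ increase strictly. They preserve every $\sigma^jF$, and by Lemma~\ref{exc} they permute the ordinary divisors. Their union contradicts Lemma~\ref{symm}.
\end{proof}

\begin{theorem}
\label{finlevels}
There are finitely many levels up to the action of $\sigma^\ZZ$, and $\Aut(K_\infty/K)$ is trivial.
\end{theorem}

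\begin{proof}
Every level is a translate of one which contains $K$ and not $K_1$. Such levels form a tree with root $K$, in which the parent of $F$ is $K\sigma F$. The vertices at depth at most $k$ lie between $K$ and $K_k$, so they are finite in number. If the tree were infinite it would have an infinite branch. The union of that branch would not contain $K_1$, contrary to Proposition~\ref{chain}.

Let $M$ be the fixed field of $\Aut(K_\infty/K)$. This group is preserved by $\gamma\mapsto\sigma^{-1}\gamma\sigma$, so $\sigma M\subseteq M$. Suppose $M\neq K_\infty$, and let $j$ be maximal with $K_j\subseteq M$. The levels $M\cap K_i$ for $i\geq j$ contain $K_j$ and not $K_{j+1}$. There are finitely many of them, so $M$ is a level.

A finite Galois subextension of $K_\infty/M$ lies in some $K_i$, so by~\eqref{RH} its ordinary ramification has mass at most $\chi(M)$. By~\eqref{RB} and Lemma~\ref{gap} it has at most $2/c$ ordinary branch divisors. Lemma~\ref{tower} now shows that $K_\infty/M$ is finite, which is absurd.
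\end{proof}

\section{Classification of periodic subvarieties of powers}
\label{classif}

We first determine the symmetries of $K_\infty$ and then convert them into subvarieties.

Let $\cC_m$ be the centralizer of $\sigma^m$ in $\Aut(K_\infty/\CC)$, and let $\cC=\bigcup_{m\geq1}\cC_m$. For $\tau\in\cC$ put $\deg\tau=[K_j:\tau K]/[K_j:K]$, where $j$ is large. This defines a homomorphism $\cC\to\QQ_{>0}$ with $\deg\sigma=q^n$.

\begin{prop}
\label{comm}
If $(X,f)$ is rigid and saturated, then $\deg$ has finite kernel $G$ and infinite cyclic image.
\end{prop}

\begin{proof}
The group $\cC_m$ permutes the levels of $(X,f^m)$. These are finite in number modulo $\sigma^m$, by Theorem~\ref{finlevels}. The stabilizer of $K$ acts faithfully on $K$ and is finite by Lemma~\ref{symm}. So $\langle\sigma^m\rangle$ has finite index in $\cC_m$, and $G_m=G\cap\cC_m$ is finite. Every value of $\deg$ has a power in $q^\ZZ$, and the positive rationals with this property form a cyclic group.

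Since $\sigma$ normalizes $G_m$, the compositum of the fields $\gamma K$ with $\gamma\in G_m$ is a level of $(X,f)$. All its translates are preserved by $G_m$. By Theorem~\ref{finlevels}, the translates of one level $F$ are preserved by $G_{m!}$ for infinitely many $m$, and hence by $G$. The action on $F$ is faithful, so $G$ is finite by Lemma~\ref{symm}.
\end{proof}

\begin{theorem}
\label{powers}
Let $(X,f)$ be rigid. There are a normal projective variety $Y$, a generically finite surjection $p:Y\to X$, a finite group $G\subseteq\Aut(Y)$, a finite endomorphism $h$ with $Gh=hG$, and $\tilde f\in Gh^r$ with $r\geq1$ and $p\circ\tilde f=f\circ p$, such that the following holds for all $N$. A subvariety of $X^N$ which projects onto each factor is periodic under $f^{\times N}$ if and only if it is the product, over the blocks $I$ of a partition of $\{1,\ldots,N\}$, of varieties
\begin{equation}
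\label{block}
\{(p\circ\gamma_i\circ h^{a_i}(y))_{i\in I}~:~y\in Y\},\qquad\gamma_i\in G,\quad a_i\geq0.
\end{equation}
\end{theorem}

\begin{proof}
Periodic subvarieties lift to covers. By Proposition~\ref{saturate} we may assume that $(X,f)$ is saturated.

\emph{Construction of $Y$.} Each $\tau\in\cC$ restricts to an embedding of $K$ in $K_\infty$, which is a point $x_\tau\in X(K_\infty)$. We have $x_{\tau\sigma}=f(x_\tau)$ and $\theta(x_\tau)=x_{\theta\tau}$. The finite set $\Theta=\{\tau:1\leq\deg\tau<q^n\}$ represents the cosets $\cC/\langle\sigma\rangle$. Let $Y$ be the normalization of the locus of $(x_\tau)_{\tau\in\Theta}$ in $X^\Theta$, and let $p$ be the projection to the coordinate $\tau=1$.

If $\deg\theta\geq1$, then $\theta\tau=\tau'\sigma^{j(\tau)}$ with $j(\tau)\geq0$, where $\tau\mapsto\tau'$ is a permutation of $\Theta$. So $\theta$ induces a finite endomorphism of $Y$, whose composite with $p$ is $x_\theta$. Let $h$ be induced by an element of least degree greater than one, and $\tilde f$ by $\sigma$. By Proposition~\ref{comm}, all these endomorphisms have the form $\gamma\circ h^a$. A power of $\tilde f$ commutes with each of them, so the varieties~\eqref{block} are periodic.

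\emph{Subvarieties of dimension $n$.} Let $Z\subseteq X^I$ have dimension $n$ and period $m$, and project onto each factor. The projections give embeddings $\iota_i:K\to\CC(Z)$ compatible with $f^m$. By Lemma~\ref{embed}, each extends to an equivariant isomorphism from $K_\infty$ onto the direct limit of $\CC(Z)$ under $f^{m*}$. Fix $i_0\in I$ and put $\theta_i=\iota_{i_0}^{-1}\iota_i\in\cC$. Then $Z$ is the locus of $(x_{\sigma^j\theta_i})_{i\in I}$ for every $j$. Taking $j$ large gives the form~\eqref{block}.

When $|I|=2$, the variety $Z$ is the locus of $(x_1,x_\theta)$, and $\deg\theta$ is the ratio of the degrees of its two projections. So only finitely many such $Z$ have degree below a given bound.

\emph{The general case.} Let $Z\subseteq X^N$ be periodic and project onto each factor, and let $Z_I$ be its projection to $X^I$. For $j\notin I$, the components of the general fibres of $Z_{I\cup\{j\}}\to Z_I$ have dimension $0$ or $n$. Otherwise they would form an invariant family in $X$. Hence $I\mapsto(\dim Z_I)/n$ is the rank function of a matroid.

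Suppose that a minimal dependent set $I$ has $s+2$ elements, with $s\geq1$. Write $Z_I\subset X^2\times X^s$. The components of a general fibre over $X^s$ have dimension $n$, have bounded degree, and project onto both factors. Over a periodic point one of them is periodic. Periodic points are dense in $X^s$, and we have seen that there are finitely many possibilities for that component. So one variety $\Gamma\subset X^2$ lies in a dense set of fibres. Then $Z_I=\Gamma\times X^s$, contrary to minimality.

All minimal dependent sets thus have two elements. Partition the indices by pairwise dependence. For each block, $Z_I$ has dimension $n$, and $Z\subseteq\prod_IZ_I$ is an inclusion of varieties of equal dimension.
\end{proof}

\section{Averaging over periodic subvarieties}
\label{average}

We turn to the main theorem. By Propositions~\ref{families}, \ref{grouptype} and~\ref{saturate}, it remains to exclude the following situation.

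\begin{reduction}
\label{red}
The system $(X,f)$ is rigid and saturated, $0<d<n$, and the set $\cP$ of periodic subvarieties of dimension $d$ has dense union.
\end{reduction}

We assume this until the contradiction is reached in the proof of Theorem~\ref{main}.

\subsection{An invariant mean}

The map $f$ permutes $\cP$ with finite orbits, which we call cycles. For $Z\in\cP$ and $t\in\ZZ$, let $Z_t$ be the image of $Z$ under the $t^{\text{th}}$ power of this permutation. For $A\subseteq\cP$ put $A[t]=\{Z:Z_t\in A\}$.

Choose an ultrafilter on the set of cycles which contains, for each proper closed $X_0\subset X$, the set of cycles whose union is not contained in $X_0$. Let $\nu(A)$ be the limit along it of the proportion $|A\cap O|/|O|$, where $O$ is the cycle. Then $\nu$ is a finitely additive probability measure on all subsets of $\cP$, and $\nu(A[t])=\nu(A)$.

We call $A$ \emph{positive} if $\nu(A)>0$. \emph{Almost all} refers to $\nu$, and we only ever discard finitely many null sets at a time. A real function is \emph{negligible} on $A$ if, for each $\epsilon>0$, its absolute value is less than $\epsilon$ at almost all $Z\in A$.

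We use three properties of a positive set $A$.
\begin{enumerate}
\item[(R1)] For each $k$ there are $0<t_1<\cdots<t_k$, each as large as we please in terms of the earlier ones, such that $A\cap A[t_1]\cap\cdots\cap A[t_k]$ is positive.
\item[(R2)] There is $m\geq1$ such that $A\cap A[m]\cap\cdots\cap A[(n-1)m]$ is positive.
\item[(R3)] Let $S(Z)$, for $Z\in A$, be irreducible subsets of a Noetherian space. There are a positive $A'\subseteq A$ and an irreducible closed set $V$ containing $S(Z)$ for all $Z\in A'$, such that each proper closed subset of $V$ contains $S(Z)$ only for a null set of $Z\in A'$. We call $V$ a \emph{hull}.
\end{enumerate}

For (R1), apply the pigeonhole proof of Poincar\'e recurrence $k$ times. For (R2), Szemer\'edi's theorem~\cite{Sz} gives $s$ such that every subset of $\{1,\ldots,s\}$ of density at least $\nu(A)/2$ contains a progression of length $n$. For a positive set of $Z$ the set $\{t\leq s:Z_t\in A\}$ has that density, and there are finitely many progressions. For (R3), take $V$ minimal such that $\{Z\in A:S(Z)\subseteq V\}$ is positive.

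\begin{lemma}
\label{generic}
A proper closed subset of $X$ contains only a null set of members of $\cP$.
\end{lemma}

\begin{proof}
Otherwise the assignment $S(Z)=Z$ has a hull $V\neq X$ on a positive set $A$. Choose $t\geq1$ with $A\cap A[t]$ positive. Its members lie in $V\cap f^{-t}V$, so $f^t(V)\subseteq V$. Every cycle meeting $A$ then lies in $\bigcup_{i<t}f^i(V)$. Thus $A$ is null, a contradiction.
\end{proof}

\subsection{Subvarieties of bounded degree}

For $0<e<n$, let $\operatorname{Ch}(e,D)$ be the part of the Chow variety which parametrizes $e$-dimensional subvarieties of $X$ of degree at most $D$.

\begin{lemma}
\label{nofamily}
There is no positive set $A$ with irreducible closed sets $S(Z)\subseteq\operatorname{Ch}(e,D)$, for $Z\in A$, such that
\begin{enumerate}
\item $Z$ lies in the closure of the union of the members of $S(Z)$, and
\item for each $t\geq1$ and almost all $Z\in A\cap A[t]$, the map $f^t$ carries a very general member of $S(Z)$ to a member of $S(Z_t)$.
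\end{enumerate}
\end{lemma}

\begin{proof}
Shrink $A$ so that the $S(Z)$ have a hull $V$, and choose $t\geq1$ with $A\cap A[t]$ positive. The members of $V$ whose image under $f^t$ belongs to $V$ form a constructible set. Its closure contains $S(Z)$ for a positive set of $Z$, so it is dense in $V$. By Lemma~\ref{generic}, the members of $V$ have dense union. So $V$ is an invariant family, contrary to simplicity.
\end{proof}

\begin{lemma}
\label{nohyp}
For each $D$, almost no $Z$ lies in a hypersurface of $X$ of degree at most $D$.
\end{lemma}

\begin{proof}
Otherwise take $e<n$ minimal such that the members $Z$ of some positive set $A$ lie in $e$-dimensional varieties $W(Z)$ of bounded degree. If $Z\in A\cap A[t]$ and $f^t(W(Z))\neq W(Z_t)$, then $Z_t$ lies in a component of their intersection. That component has smaller dimension, and its degree is bounded in terms of $t$. So this happens only on a null set, and $S(Z)=\{W(Z)\}$ contradicts Lemma~\ref{nofamily}.
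\end{proof}

\begin{nota}
From now on a divisor on $Z\in\cP$ means a divisor on its normalization, and masses on $Z$ are taken with respect to $L|_Z$. Put $\kappa(Z)=-\mu(\omega_Z)$. For $t\geq0$, the map $f^t:Z\to Z_t$ and its ramification divisor $R$ satisfy
\begin{equation}
\label{scale}
\mu(f^{t*}D)=q^t\mu(D),\qquad\mu(R)=q^t\kappa(Z_t)-\kappa(Z).
\end{equation}
Taking for $t$ the period of $Z$ shows that $\kappa(Z)\geq0$. Hence $\mu(R)\leq q^t\kappa(Z_t)$.
\end{nota}

\begin{prop}
\label{kappa}
The function $\kappa$ is negligible on $\cP$.
\end{prop}

\begin{proof}
Let $x$ be a point of a resolution $\tilde Z$ which is generic over a countable field of definition. Let $\operatorname{Loc}_D(x)$ be the closure of the union of $x$ and the rational curves through $x$ of $L$-degree at most $D$. These curves are free and form a bounded family. The dimension $e(Z,D)$ of $\operatorname{Loc}_D(x)$ does not depend on $x$.

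We claim that if $e(Z,2D)=e(Z,D)=e\geq1$, then $\operatorname{Loc}_D(x)$ is irreducible of degree at most $D^e$. The argument is the usual one with chains of rational curves. Let $F$ be an $e$-dimensional component, and let $y\in F$ be generic over a field of definition of $x$ and $F$. As $x\in F$, the point $y$ is also generic in $\tilde Z$.

A chain of two free curves can be smoothed keeping one point fixed~\cite[II.7.6]{Ko}. So any rational curve of degree at most $D$ through $y$ lies in $\operatorname{Loc}_{2D}(x)$. Its conjugates sweep out an irreducible subvariety of $\operatorname{Loc}_{2D}(x)$ containing $F$, which must be $F$. Hence $\operatorname{Loc}_D(y)=F$. No nonzero section of $mL$ on $F$ can then vanish to order greater than $mD$ at the smooth point $y$, and so $\deg F\leq D^e$. This proves the claim at $y$, and therefore at every generic point.

Suppose now that $\kappa\geq\epsilon>0$ on a positive set. Apply the theorem of Miyaoka and Mori~\cite[II.5.8]{Ko} to a general curve section of the normalization of $Z$. It gives $e(Z,2d/\epsilon)\geq1$ on that set.

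Choose $e\geq1$ maximal such that $A=\{Z:e(Z,D)=e\}$ is positive for some $D$. For each $D'\geq D$ we have $e(Z,2D')=e$ for almost all $Z\in A$. For those $Z$ the claim shows that $\operatorname{Loc}_{D'}(x)=\operatorname{Loc}_D(x)$, and that this is irreducible of degree at most $D^e$. Discard a null set, and let $S(Z)\subseteq\operatorname{Ch}(e,D^e)$ be the closure of the set of images in $X$ of these varieties.

The map $f^t$ multiplies the degree of a curve by at most $q^t$. So it carries $\operatorname{Loc}_D(x)$ into $\operatorname{Loc}_{q^tD}(f^tx)$. For almost all $Z\in A\cap A[t]$ the latter is a member of $S(Z_t)$, and it has the same dimension. This contradicts Lemma~\ref{nofamily}.
\end{proof}

\section{Tangency and ramification}
\label{tangency}

We show that the members of $\cP$ meet a free divisor often, meet it transversally, and meet its conjugates in a cover equally often. We then prove the main theorem.

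\begin{nota}
For a closed set $S\subset X$ not containing $Z$, let $\cnt_Z(S)$ be the total mass of the prime divisors of $Z$ which map into $S$, each counted once. By~\eqref{scale}, $\cnt_Z(f^{-t}S)\leq q^t\cnt_{Z_t}(S)$.

For a tuple $\mathbf w$ of rational functions on $Z$, or on a finite normal cover of $Z$, the polar divisor $(\mathbf w)_\infty$ is the maximum of the polar divisors of its entries. Put $\hgt_Z(\mathbf w)=\mu((\mathbf w)_\infty)$. For fixed $S\neq X$ and $w\in K$, both $\cnt_Z(S)$ and $\hgt_Z(w)$ are defined and bounded for almost all $Z$.
\end{nota}

\subsection{Counting intersections}

\begin{fact}[\cite{BM}]
\label{abc}
Let $w_1,\ldots,w_r$ be nonzero functions on a smooth projective curve of genus $g$, with $s$ distinct zeros and poles altogether. If their sum vanishes and no proper subsum does, then $\deg(w_1/w_2)\leq r^2(s+\max\{0,2g-2\})$.
\end{fact}

\begin{lemma}
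\label{often}
If $B$ is free, then $\cnt_Z(B)$ is not negligible on any positive set.
\end{lemma}

\begin{proof}
Suppose that it is negligible on $A$. Choose $t_1<\cdots<t_{\rho+n+1}$ by (R1), and put $A'=\bigcap_iA[t_i]$ and $S=\bigcup_if^{-t_i}B$. Then $\cnt_Z(S)$ is negligible on $A'$. Take a relation $w_1+\cdots+w_r=0$ supported on $S$, as in Lemma~\ref{units}, and put $w=w_1/w_2$. For almost all $Z$, no proper subsum vanishes on $Z$.

Apply Fact~\ref{abc} to the functions $\sigma^tw_i$ on a general curve section of the normalization of $Z_{-t}$. Since $\kappa\geq0$, adjunction gives $2g-2\leq(d-1)\deg Z_{-t}$. Dividing by $\deg Z_{-t}$, we find
$$
q^t\hgt_Z(w)\leq r^2(q^t\cnt_Z(S)+d-1).
$$
Letting $t\to\infty$ shows that $\hgt_Z(w)$ is negligible on $A'$.

By (R2) there is $m\geq1$ such that $\sum_{i<n}\hgt_Z(\sigma^{im}w)$ is negligible on a positive set. But these $n$ functions are algebraically independent by Lemma~\ref{indep}. On a model of $X$ where they are morphisms, the sum of their polar divisors is big. It is thus $\QQ$-linearly equivalent to $aL$ plus an effective divisor, for some $a>0$. By Lemma~\ref{generic} the sum of the heights is at least $a$ for almost all $Z$, a contradiction.
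\end{proof}

\subsection{Tangent spaces}

The following is a form of Jouanolou's theorem.

\begin{fact}[{\cite[Theorem 6.1]{BLLM}}]
\label{jou}
If finitely many derivations of a finitely generated domain over $\CC$ all preserve infinitely many common prime ideals of height one, then they annihilate a common nonconstant element of its fraction field.
\end{fact}

Fix a smooth affine open set $X^0$, inside a standard affine chart of the embedding by $L$, with \'etale coordinates $x_1,\ldots,x_n$. When $x_1,\ldots,x_d$ are algebraically independent on $Z$, let $\partial_1,\ldots,\partial_d$ be the dual derivations of $\CC(Z)$. For $u\in\CC(Z)^*$, let $|u|$ be the reduced divisor of its zeros and poles.

\begin{lemma}
\label{jets}
Let $A$ be positive. After shrinking $A$ to a positive subset and renumbering, $x_1,\ldots,x_d$ are independent on each $Z\in A$. Moreover there are a smooth affine variety $T\subseteq\mathbb A^M$, a smooth map $T\to X^0$, derivations $\delta_1,\ldots,\delta_d$ of $\cO(T)$, and for each $Z\in A$ a rational lift $Z\dashrightarrow T$ and an effective divisor $E_Z$, with the following properties.
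\begin{enumerate}
\item Each proper closed subset of $T$ contains almost none of the lifts. The mass of $E_Z$ and the heights on $Z$ of the coordinates of $T$ are bounded.
\item For $u\in\cO(X^0)$, the restriction of $\delta_iu$ to $Z$ is $\partial_iu$. If $u$ vanishes to order one along a prime divisor of $T$, then some $\delta_iu$ does not vanish along it.
\item At the generic point of a prime divisor of $Z$ outside $E_Z$, the lift is regular and $x_1,\ldots,x_d$ are \'etale coordinates.
\item For $u\in\CC(Z)^*$ we have $|u|-E_Z\leq(\partial_1u/u,\ldots,\partial_du/u)_\infty\leq|u|+E_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{generic}. On $Z$ put $P_Z=2\sum_j(x_j)_\infty$, a divisor of bounded mass. Every exterior product of the $dx_j$ has poles bounded by $P_Z$. So
$$
\Delta_Z=\dv(dx_1\wedge\cdots\wedge dx_d)+P_Z
$$
is effective, and its mass is bounded because $\kappa(Z)\geq0$. The functions $\lambda_{ij}=\partial_ix_j$, for $i\leq d<j$, are ratios of such products, and their poles are bounded by $\Delta_Z$. They define a lift of $Z$ to $X^0\times\mathbb A^{d(n-d)}$.

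Take a hull of these lifts. It dominates $X^0$ by Lemma~\ref{generic}. Let $T$ be an affine open subset of it which is smooth over $X^0$. By smoothness, the derivation
$$
\delta_i=\frac{\partial}{\partial x_i}+\sum_{j>d}\lambda_{ij}\frac{\partial}{\partial x_j}:\cO(X^0)\to\cO(T)
$$
extends to $\cO(T)$. Consider these extensions together with finitely many generators of the derivations of $\cO(T)$ over $\cO(X^0)$.

Suppose that all of them annihilate a nonconstant $\phi\in\CC(T)$. Then $\phi$ is algebraic over $K$. It is constant on almost all the lifts, whose tangent spaces lie in the span of these derivations. Substituting that constant in the minimal polynomial of $\phi$ gives a hypersurface of bounded degree containing $Z$. This contradicts Lemma~\ref{nohyp}.

By Fact~\ref{jou}, only finitely many prime divisors of $T$ are preserved by all the derivations. We shrink $T$ to remove them, and then (2) holds. The coordinates of $T$ are fixed rational expressions in the $\lambda_{ij}$ and in elements of $K$. So after discarding a null set they have bounded height.

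Let $E_Z$ be the sum of $P_Z$, $\Delta_Z$ and the polar divisors of these coordinates. Then (1) and (3) hold, and (3) gives the lower bound in (4). For the upper bound, write $\partial_iu/u$ as the quotient of $\pm(du/u)\wedge\bigwedge_{j\leq d,\,j\neq i}dx_j$ by $dx_1\wedge\cdots\wedge dx_d$.
\end{proof}

Let $B$ be a prime divisor of $X$, and let $B^0\subseteq B$ be a dense open set along which $X$ and $B$ are smooth. A prime divisor $D$ of $Z$ mapping into $B$ is \emph{transverse} if its generic point maps into $B^0$ and a local equation of $B$ has order one along $D$.

\begin{prop}
\label{transverse}
If $B$ is free, then for every choice of $B^0$ the total mass of the nontransverse prime divisors of $Z$ over $B$ is negligible.
\end{prop}

\begin{proof}
Suppose that it is at least $\epsilon>0$ on a positive set $A$, and apply Lemma~\ref{jets}. Put $e=\dim T\geq2$. The degree of a function on $T$ is its least degree as a polynomial in the coordinates. Implied constants do not depend on the parameters $t$, $k$ and $m$ below.

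Choose homogeneous forms $s$ and $s'$, with $s'$ not vanishing on $B$, such that $s$ is a local equation for $B$ where $s'\neq0$, and $B\cap\{s'\neq0\}\subseteq B^0$. Their pullbacks by $f^t$, dehomogenized, are functions $s_t,s'_t\in\cO(X^0)$ of degree $O(q^t)$.

Let $B_t\subset T$ be the preimage of $f^{-t}B$. Since $B$ is free and $T\to X^0$ is smooth, $s_t$ vanishes to order one along each component of $B_t$. By Lemma~\ref{jets}(2), for a general linear combination $\delta$ of the $\delta_i$ the set
$$
\Sigma_t=B_t\cap\{s'_t\cdot\delta s_t=0\}
$$
has pure codimension two. By B\'ezout's theorem its degree is $O(q^{2t})$.

Let $D$ be a prime divisor of $Z$ outside $E_Z$ which lies over a nontransverse divisor of $Z_t$. Either $s'_t$ vanishes on $D$, or $\ord_Ds_t\geq2$ and all the $\partial_is_t$ vanish on $D$. In both cases $D$ maps into $\Sigma_t$.

Choose $t_1,\ldots,t_k$ by (R1), and let $Z\in A\cap\bigcap_iA[t_i]$. Let $\mathcal D_i$ be the set of divisors $D$ as above, for $t=t_i$, which do not map into $f^{-t_j}B$ for any $j<i$. These sets are disjoint. By~\eqref{scale} the total mass of $\mathcal D_i$ is at least
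$$
q^{t_i}(\epsilon-\kappa(Z_{t_i}))-O\Big(1+\sum_{j<i}q^{t_j}\Big).
$$
If the $t_i$ increase quickly enough, Proposition~\ref{kappa} shows that this is at least $\epsilon q^{t_i}/2$ for almost all such $Z$.

We now construct an auxiliary polynomial. The functions on $T$ of degree at most $m$ form a space of dimension $\gg m^e$. Let $\Sigma$ be a component of $\Sigma_{t_i}$. From a fixed finite set of generators of the vector fields on $T$, choose $\zeta_1,\zeta_2$ spanning the normal space at the generic point of $\Sigma$. A function $P$ vanishes to order $\ell\leq m$ along $\Sigma$ as soon as the functions $\zeta_1^a\zeta_2^bP$, for $a+b<\ell$, vanish on $\Sigma$. These have degree $O(m)$. For large $m$ this amounts to $O(\ell^2m^{e-2}\deg\Sigma)$ linear conditions.

Take
$$
\ell_i=\lfloor\eta\,m\,k^{-1/2}q^{-t_i}\rfloor
$$
along $\Sigma_{t_i}$. The total number of conditions is $O(\eta^2m^e)$. So there is $\eta>0$, independent of $k$, such that for large $m$ some nonzero $P$ of degree at most $m$ satisfies them all. Since $T$ is smooth, $P$ has order at least $\ell_i$ at every point of $\Sigma_{t_i}$.

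For almost all $Z$ as above, $P|_Z$ is nonzero. Its poles have mass $O(m)$. Its zeros have mass at least
$$
\sum_i\ell_i\,\epsilon q^{t_i}/2\geq\epsilon\eta m\sqrt k/4.
$$
The two masses are equal, which is impossible when $k$ is large.
\end{proof}

\subsection{Lifts to finite covers}

We need a quantitative form of the equality case in the Khovanskii--Teissier inequalities. It follows at once from the Diskant inequality of Boucksom, Favre and Jonsson.

\begin{fact}[{\cite[Theorem F]{BFJ}}]
\label{diskant}
Let $\alpha,\beta$ be big and nef classes on a projective variety of dimension $e\geq2$. Suppose that $(\alpha^e)=(\beta^e)$ and $(\alpha^{e-1}\cdot\beta)\leq(1+\eta)(\alpha^e)$, where $0<\eta\leq1$. Then $\alpha-(1-C\eta^{1/e})\beta$ is pseudo-effective, with $C$ depending only on $e$.
\end{fact}

A \emph{lift} of $Z$ to a finite cover $X_W$ is the normalization of a component of the preimage of $Z$.

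\begin{prop}
\label{lifts}
Let $W/K$ be a finite extension which is branched along a free divisor $B$ and whose Galois closure $F$ is linearly disjoint from $K_\infty$. There is no positive set $A$ with lifts $Z'$ to $X_W$, for $Z\in A$, such that the mass of the ramification divisor of $Z'\to Z$ is negligible on $A$.
\end{prop}

\begin{proof}
Suppose there is one. Let $\Gamma=\Gal(F/K)$, and choose lifts $Z''$ to $X_F$ lying over the $Z'$.

\emph{Step 1: the conjugates are met unequally.} Let $R$ be a prime divisor of $X_F$ over $B$ whose image in $X_W$ is ramified over $X$. Let $\ell$ be the ramification index of $R$ over $X$.

Choose $b\in K$ with a simple zero along $B$ and with all its zeros and poles free. Only countably many divisors are not free, so we may divide a very general section of $mL-B$ by one of $mL$. Choose $z\in F$ with a pole of order $\ell$ along $R$ and no pole along any other prime divisor over $\dv b$.

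On each component $B'$ of $\dv b$, take the open set defining transversality so small that the following hold. It avoids the other components of $\dv b$, of the branch locus, and of the images of the divisors of the conjugates of $z$. Over it, the prime divisors of $X_F$ above $B'$ are disjoint. Over $B^0$ both covers are then given locally by extracting roots of a local equation of $B$.

Pull back to $Z''$ the sum of the transverse divisors of $Z$ over $B$. For $\gamma\in\Gamma$, let $\theta_Z(\gamma)$ be the mass of the part of this divisor which maps into $\gamma R$. By the local description, $\theta_Z(1)$ is at most twice the mass of the ramification divisor of $Z'\to Z$. So it is negligible on $A$. By Lemma~\ref{often} and Proposition~\ref{transverse}, $\sum_\gamma\theta_Z(\gamma)$ is not negligible. After shrinking $A$, we have one $\gamma$ and one $\epsilon>0$ with
\begin{equation}
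\label{unequal}
\theta_Z(\gamma)-\theta_Z(1)\geq\epsilon\qquad(Z\in A).
\end{equation}
Shrink $A$ again by Lemma~\ref{jets}, and put $e=\dim T$. Implied constants will not depend on $k$ or on the $t_i$ below.

\emph{Step 2: independent copies of the cover.} Each $F_t=K\sigma^tF$ is Galois over $K$ with group $\Gamma$. By Lemma~\ref{freebranch}, the branch divisors of its nontrivial subextensions have mass tending to infinity with $t$. So $F_t$ is linearly disjoint from any given finitely generated extension of $K$ when $t$ is large. By (R1) we may choose $t_1,\ldots,t_k$ such that $A'=A\cap\bigcap_iA[t_i]$ is positive and
$$
\mathcal F=\CC(T)\otimes_KF_{t_1}\otimes_K\cdots\otimes_KF_{t_k}
$$
is a field. It is Galois over $\CC(T)$ with group $\Gamma^k$.

For almost all $Z\in A'$, a normalized component of the fibre product of the pullbacks of the $(Z_{t_i})''$ is a finite cover of $Z$ with a rational map to a given model of $\mathcal F$. We compute heights on this cover.

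Put $\mathbf a_i=(\delta_j\sigma^{t_i}b/\sigma^{t_i}b)_{j\leq d}$, and $z_{i,g}=\sigma^{t_i}(gz)$ for $g\in\Gamma$. Compare $(\mathbf a_i)_\infty$ with the pullback of the sum of the transverse divisors of $Z_{t_i}$ over $\dv b$. By Lemma~\ref{jets}(4), equation~\eqref{scale}, and Propositions~\ref{kappa} and~\ref{transverse}, the positive and negative parts of their difference have mass $O(1)$ for almost all $Z\in A'$.

The minimum of that pullback and $(z_{i,g})_\infty$ has mass $q^{t_i}\theta_{Z_{t_i}}(g)$. The minimum of two divisors is their sum less their maximum. Hence
\begin{equation}
\label{gcd}
\hgt_Z(\mathbf a_i)+\hgt_Z(z_{i,g})-\hgt_Z(\mathbf a_i,z_{i,g})=q^{t_i}\theta_{Z_{t_i}}(g)+O(1).
\end{equation}

\emph{Step 3: conjugates have the same average height.} Let $\mathbf w_{i,g}$ be either $z_{i,g}$ for all $i$, or $(\mathbf a_i,z_{i,g})$ for all $i$. We claim that for almost all $Z\in A'$,
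\begin{equation}
\label{equal}
\frac1k\sum_iq^{-t_i}\big(\hgt_Z(\mathbf w_{i,\gamma})-\hgt_Z(\mathbf w_{i,1})\big)=O(k^{-1/e}).
\end{equation}

Take a $\Gamma^k$-equivariant normal projective model of $\mathcal F$ on which the coordinates of $T$ and all the $\mathbf w_{i,g}$ define morphisms to projective spaces. Let $H$ be the polar divisor of the coordinates, which is big and nef. Let $D_{i,g}=q^{-t_i}(\mathbf w_{i,g})_\infty$, which is nef. Each entry of $\mathbf w_{i,g}$ is a root of a polynomial whose coefficients are functions on $T$ of degree $O(q^{t_i})$. So $CH-D_{i,g}$ is $\QQ$-linearly equivalent to an effective divisor for a constant $C$. Every intersection product of $e$ of these divisors is therefore $O((H^e))$. Put
$$
\alpha=H+\frac1k\sum_iD_{i,1},\qquad\beta=H+\frac1k\sum_iD_{i,\gamma}.
$$
These are conjugate under $\Gamma^k$, so $(\alpha^e)=(\beta^e)\geq(H^e)$.

Expand $(\alpha^{e-1}\cdot(\beta-\alpha))$. Consider a term involving $D_{i,\gamma}-D_{i,1}$ in which the index $i$ does not occur in any other factor. It vanishes, because the $i^{\text{th}}$ copy of $\Gamma$ fixes the other factors. The remaining terms have total weight $O(1/k)$. Thus
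$$
(\alpha^{e-1}\cdot\beta)\leq(1+O(1/k))(\alpha^e).
$$
By Fact~\ref{diskant}, for large $k$ there is a rational $\eta=O(k^{-1/e})$ such that $\alpha-(1-\eta)\beta$ is big. By Lemma~\ref{jets}(1) its pullback has nonnegative mass for almost all $Z\in A'$. The same holds with $\alpha$ and $\beta$ exchanged, and both have mass $O(1)$. This proves~\eqref{equal}.

Combining~\eqref{gcd} and~\eqref{equal}, we find for almost all $Z\in A'$ that
$$
\frac1k\sum_i\big(\theta_{Z_{t_i}}(\gamma)-\theta_{Z_{t_i}}(1)\big)=O(k^{-1/e}).
$$
For large $k$ this contradicts~\eqref{unequal}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}
\label{main}
For a polarized endomorphism $f$ of a normal complex projective variety $X$, the following are equivalent.
\begin{enumerate}
\item The intermediate periodic subvarieties are Zariski dense.
\item There is an invariant family.
\item Some cover has an equivariant dominant rational map to a variety of dimension strictly between $0$ and $\dim X$.
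\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{families} shows that (2) and (3) are equivalent and imply (1). It remains to derive a contradiction from Reduction~\ref{red}.

Around a cycle of length $m$, the degrees of the maps $Z_{-1}\to Z$ have product $q^{md}$, and each is at most $q^n$. So the set of $Z$ for which this degree exceeds one has measure at least $d/n$. Choose an ultrafilter $\mathcal U$ on $\cP$ which contains this set and the complement of every null set. All its members are positive.

For $j\geq0$ let $\cK_j$ be the ultraproduct of the fields $\CC(Z_{-j})$. Pullback by $f$ gives finite extensions $\cK_0\subseteq\cK_1\subseteq\cdots$, with $\cK_1\neq\cK_0$. By Lemma~\ref{generic}, sending $\sigma^{-j}u$ to the class of $(u|_{Z_{-j}})_Z$, for $u\in K$, embeds $K_j$ in $\cK_j$. These embeddings are compatible, and $\cK_j=\cK_0K_j$. Extend them to an embedding of $\Omega$ in an algebraic closure of $\cK_0$.

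Choose an automorphism $\gamma$ of this algebraic closure over $\cK_0$ which is not the identity on $K_1$. If $\gamma K_\infty\subseteq K_\infty$, then $\gamma$ restricts to a nontrivial automorphism of the algebraic extension $K_\infty/K$. This is excluded by Theorem~\ref{finlevels}. So $W=\gamma K_s$ is not contained in $K_\infty$ for some $s$. By Lemma~\ref{freebranch}, for some $j$ the extension $WK_j/K_j$, viewed as a cover of $X$, satisfies the hypotheses of Proposition~\ref{lifts}.

The field $W\cK_j$ is generated over $\cK_j$ by $WK_j$. It is also the compositum of $\cK_j$ with a conjugate of $\cK_s$ over $\cK_0$. By \L o\'s's theorem, for a set of $Z$ belonging to $\mathcal U$, the variety $Z_{-j}$ therefore has a lift to this cover which is a normalized component of $Z_{-j}\times_ZZ_{-s}$.

By~\eqref{RB} and~\eqref{scale}, the branch divisor of $Z_{-s}\to Z$ has mass at most $q^{ns}\kappa(Z)$. So the ramification divisor of the lift over $Z_{-j}$ has mass at most $q^{j+ns}\kappa(Z)$. This is negligible by Proposition~\ref{kappa}, and we have contradicted Proposition~\ref{lifts}.
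\end{proof}

\section{Applications}
\label{applications}

We apply the two main theorems to orbits and to commuting maps, and we give a criterion for simplicity.

\subsection{Closures of orbits}

\begin{theorem}
\label{orbits}
Let $(X,f)$ be simple. There are finitely many intermediate periodic subvarieties whose union $X_0$ contains all the others. Every orbit of $f$ is finite, Zariski dense, or eventually contained in $X_0$.
\end{theorem}

\begin{proof}
Let $X_0$ be the closure of the union of the intermediate periodic subvarieties. It is proper by Theorem~\ref{main}. Since $f(X_0)=X_0$, its components are permuted by $f$, and none of them is a point.

If an orbit is infinite and not dense, the components of maximal dimension of its closure are intermediate and are mapped among themselves. One of them is periodic, so the orbit enters $X_0$.
\end{proof}

Simplicity can be read from the monodromy of the iterates. The hypothesis of the next result holds, for example, if for each $j$ the monodromy group of $f^j$ is the full iterated wreath product of symmetric groups.

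\begin{corollary}
Let $x$ be the generic point of $X$. Suppose that for each $j\geq1$ the points $x'$ with $f^j(x')=f^j(x)$ and $f^{j-1}(x')\neq f^{j-1}(x)$ are conjugate over $K$. Then $(X,f)$ is simple, and the conclusions of Theorem~\ref{orbits} hold.
\end{corollary}

\begin{proof}
Suppose that $V$ is a family of $e$-dimensional varieties, invariant under $f^m$. Let $(v,x)$ be the generic point of its total space, and let $F$ be the algebraic closure of $K$ in $\CC(v,x)$. The restriction of $f^{mk}$ to $W_v$ has degree $q^{mke}$. So there is $x'\in W_v$ with $f^{mk}(x')=f^{mk}(x)$ and $f^{m(k-1)}(x')\neq f^{m(k-1)}(x)$.

The degree of $x'$ over $\CC(v,x)$, and hence over $F$, is at most $q^{mke}$. By hypothesis its degree over $K$ is at least $q^{nm(k-1)}$. Since $e<n$, this is impossible for large $k$.
\end{proof}

\subsection{Commuting maps}

\begin{theorem}
\label{commute}
Let $(X,f)$ be simple and not of group type. If a dominant rational map $\psi:X\dashrightarrow X$ commutes with an iterate of $f$, then $\psi^k=f^l$ for some $k\geq1$ and $l\geq0$.
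\end{theorem}

\begin{proof}
The graph of $\psi$ is a periodic subvariety of $X^2$ of dimension $n$ which projects onto both factors. Lift it to the square of a saturated cover, and let $\cC$ be the group attached to that cover. By the proof of Theorem~\ref{powers}, the lift is the locus of $(x_1,x_\theta)$ for some $\theta\in\cC$. This means that $\theta$ restricts to $\psi^*$ on $\CC(X)$. By Proposition~\ref{comm} we have $\theta^k=\sigma^l$ for some $k\geq1$ and $l\in\ZZ$. Finally $l\geq0$, because $\deg\theta=\deg\psi\geq1$.
\end{proof}

\end{document}
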